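# Metric measure spaces with two-sided Ricci bounds are Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sturm defined upper Ricci bounds for metric measure spaces through the short-time Wasserstein distance between heat kernels. We prove that an RCD$(K,N)$ space satisfying his strong bound is a weighted Riemannian manifold without boundary. Its metric and weight lie in $W^{2,p}_{\rm loc}$ for every $p<\infty$, and the bound holds almost everywhere with the same constant. No non-collapsing or injectivity radius assumption is made. We also characterize manifolds of this regularity with bounded Ricci curvature by a first-order condition on the Gigli–Mantegazza flow. Consequently, synthetic Einstein spaces are smooth, and the non-collapsing conjecture of Erbar, Li and Schultz holds for compact rough Ricci flows.

## 1. Introduction

Let $(X,d,m)$ be an RCD$(K,N)$ space with $N<\infty$, full support and essential dimension $n\ge1$. Let $P_t$ be its heat semigroup and $\mu_{t,x}=p_t(x,\cdot)m$ its heat kernel measure. Sturm [St] introduced
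$$\vartheta^+(x,y)=-\liminf_{t\downarrow0}\frac1t\log\frac{W_2(\mu_{t,x},\mu_{t,y})}{d(x,y)},\qquad \vartheta^*(x)=\limsup_{y,z\to x}\vartheta^+(y,z).$$
He calls $\kappa$ a *strong upper Ricci bound* if $\vartheta^*\le\kappa$. This is the definition of "$\mathrm{Ric}\le\kappa$" used in [ES].

Let $\ell(\gamma)$ be the length of a curve, and let $\ell_t(\gamma)$ be the $W_2$-length of $s\mapsto\mu_{t,\gamma_s}$. This is its length in the flow of Gigli and Mantegazza [GM]. Sturm calls $\kappa$ a *weak upper Ricci bound* if $\ell_t(\gamma)\ge e^{-\kappa t-o(t)}\ell(\gamma)$ for each geodesic $\gamma$. Geodesics are always minimizing.

Two-sided synthetic bounds on sectional curvature force a $W^{2,p}$ Riemannian structure, by Nikolaev's theorem [Ni]. We settle the corresponding question for Ricci curvature.

### Previous results

Erbar and Sturm [ES] proved that an RCD metric measure *cone* with a strong upper bound is Euclidean. Spherical cones are treated in [ELS]. In November 2026, Li [Li] listed as open whether $\vartheta^*=\infty$ at boundary points. He also conjectured that $\vartheta^*=\infty$ at conic singularities whose fibre is not the unit sphere.

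Riemannian regularity was known under other hypotheses. Kapovitch, Kell and Ketterer [KKK] obtained a $C^0\cap BV$ metric from an upper bound on *sectional* curvature. Honda and Zhang [HZ] improved this to a Lipschitz metric. Assuming instead a *positive injectivity radius*, they obtained a $W^{1,p}$ metric, and smoothness if the Bochner identity also holds.

### New results

Call an open set $\Omega\subset X$ a *$W^{2,p}$ manifold* if it is covered by charts onto open subsets of $\mathbb R^n$ such that:

- the coordinates are harmonic for the Laplacian $\Delta$ of $(X,d,m)$;
- $d$ is locally the distance of a Riemannian metric $g$, and $m=e^{-V}\mathrm{vol}_g$;
- $g,V\in W^{2,p}_{\rm loc}$ for every $p<\infty$.

Then $g,V\in C^{1,\alpha}_{\rm loc}$ for every $\alpha<1$, and $\mathrm{Ric}_V=\mathrm{Ric}_g+\nabla^2V$ is defined almost everywhere.

**Theorem A.** *For $\Omega\subset X$ open and $\kappa\in\mathbb R$, the following are equivalent.*

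(i) *For every $\kappa'>\kappa$, each point of $\Omega$ has a neighbourhood $U$ and a $t_0>0$ such that $\ell_t(\gamma)\ge e^{-\kappa't}\ell(\gamma)$ for all $t<t_0$ and all geodesics $\gamma$ in $U$.*

(ii) *The same holds for all Lipschitz curves in $U$.*

(iii) *$\Omega$ is a $W^{2,p}$ manifold and $Kg\le\mathrm{Ric}_V\le\kappa g$ almost everywhere.*

Condition (i) is Sturm's weak bound, required locally uniformly.

**Theorem B.** *If $\vartheta^*\le\kappa$ on $\Omega$, then* (iii) *holds.*

Section 8 shows that the converse of Theorem B fails, and that $W^{2,p}$ cannot be improved to $C^{1,1}$ in Theorem A.

**Corollary C.** (a) *The set $\{\vartheta^*<\infty\}$ is open and is a $W^{2,p}$ manifold. In particular, $\vartheta^*=\infty$ at every point with a non-Euclidean tangent cone.*

(b) *Suppose that $\vartheta^*\le K$ on $X$, or that* (i) *holds on $X$ with $\kappa=K$. Then $X$ is a smooth manifold with $\mathrm{Ric}_g=Kg$, and $m$ is a constant multiple of $\mathrm{vol}_g$.*

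Part (a) answers both of Li's questions for RCD spaces.

**Corollary D.** *Let $(X,d_t,m_t)$ be a compact rough Ricci flow in the sense of* [ELS] *(see Section 7). Then almost every time slice is a $W^{2,p}$ manifold. If the flow is also a rough $N'$-super-Ricci flow for some $N'<\infty$, then $m_t$ is a multiple of Hausdorff measure for almost every $t$.*

The last assertion was conjectured in [ELS, §1.1].

We do not treat Sturm's weak bound without uniformity, or Li's questions without a lower Ricci bound. Nor do we treat the entropic upper bounds and flows of [St, ELS], which do allow singularities.

### Method

Gang [Ga] computed the second-order expansion of the Gigli–Mantegazza metric on smooth manifolds. He writes that metric as the maximum of a concave quadratic functional, so that the deficit of a trial function is exactly the square of its error.

We use this principle in both directions. Used forwards (Section 4), it gives an expansion for $W^{2,p}$ metrics. Used backwards (Section 5), it turns a deficit $O(t)$ into an error $O(\sqrt t)$: the maximizers are almost orthonormal coordinates on balls of radius $\sqrt t$. This constructs the manifold. Theorem B uses the same regularity scheme, with couplings supplying the initial estimates.

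## 2. Standard tools

Write $d_y=d(\cdot,y)$, and $\operatorname{avg}_B$ for the $m$-average over $B$. Times and radii are small. Constants $C$ may depend on $K,N,\kappa'$, and on a chart, cutoff or compact set once these are fixed.

**Geometry** [G1, GRS]. The space is proper and geodesic and supports a local Poincaré inequality. For $s\le r$ one has $m(B_r(x))\le C(r/s)^Nm(B_s(x))$. On bounded sets, $\Delta d_y^2\le C$.

For each $y$ and almost every $z$ there is a unique geodesic $\gamma_{zy}:[0,1]\to X$ from $z$ to $y$. Moreover, for Lipschitz $h$,
$$\gamma_{\cdot\, y}(s)_\#\big(m|_{B_1(y)}\big)\le \frac{C\,m}{(1-s)^{N}},\qquad \frac d{ds}h(\gamma_{zy}(s))=-d(z,y)\langle\nabla h,\nabla d_y\rangle(\gamma_{zy}(s)), \tag{1}$$
the second identity holding for almost every $(z,s)$.

**Heat flow** [JLZ, J, AGS, Sa, EKS]. With $\mathsf v=m(B_{\sqrt t}(x))$, the Gaussian bounds are
$$\mathsf v\,p_t(x,y)\ge C^{-1}e^{-d^2(x,y)/3t},\qquad \mathsf v\big(p_t+\sqrt t\,|\nabla_yp_t|+t|\partial_tp_t|\big)\le Ce^{-d^2(x,y)/5t}.$$
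The Harnack inequality gives $P_\tau F\le CP_tF(x)$ on $B_{16\sqrt t}(x)$ for $F\ge0$ and $\tau\in[t/4,t/2]$. Almost everywhere,
$$|\nabla P_tf|\le e^{-Kt}P_t|\nabla f|,\qquad t|\nabla P_tf|^2\le CP_t(f^2),\qquad t|\Delta P_tf|^2\le CP_t|\nabla f|^2. \tag{2}$$

**Calculus** [G2, BS, GP, MN]. The tangent module has dimension $n$, so gradients may be viewed as $\mathbb R^n$-valued functions. A *test function* is a bounded Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}\cap L^\infty$. Test functions form an algebra that is preserved by $P_t$ and contains $p_t(x,\cdot)$. There are test cutoffs $\chi$, equal to $1$ on $B_r$ and supported in $B_{2r}$, with $r|\nabla\chi|+r^2|\Delta\chi|\le C$. We use them to localize without comment.

Functions in $D(\Delta)$ have $L^2$ Hessians. For Lipschitz ones, $d\langle\nabla f,\nabla h\rangle=\nabla^2f(\nabla h,\cdot)+\nabla^2h(\nabla f,\cdot)$. For test functions, Gigli's measure-valued Ricci tensor satisfies
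$$\Delta\langle\nabla f,\nabla h\rangle=2\langle\nabla^2f,\nabla^2h\rangle+2\,\mathbf{Ric}(\nabla f,\nabla h)+\langle\nabla f,\nabla\Delta h\rangle+\langle\nabla\Delta f,\nabla h\rangle, \tag{3}$$
where a function is identified with its product with $m$. The tensor $\mathbf{Ric}_K=\mathbf{Ric}-K\langle\cdot,\cdot\rangle m$ is nonnegative.

The tensor $\mathbf{Ric}$ is continuous on the Hodge–Sobolev space and linear over test functions [G2, §3.6]. Suppose $u,w^i,h$ are test functions and $\nabla u=\sum c_i\nabla w^i$ on an open set, with $c_i\in C^0\cap W^{1,2}_{\rm loc}$. Approximating $\chi c_i$ by $P_\varepsilon(\chi c_i)$ gives, on that set,
$$\mathbf{Ric}(\nabla u,\nabla h)=\sum_i c_i\,\mathbf{Ric}(\nabla w^i,\nabla h). \tag{4}$$

We need two consequences of (3). First, for $w=P_\tau f$ and $0<\tau<t$,
$$-\frac d{d\tau}\Big[e^{2K\tau}P_{t-\tau}|\nabla w|^2(x)\Big]=2e^{2K\tau}\int p_{t-\tau}(x,\cdot)\,d\big[|\nabla^2w|^2m+\mathbf{Ric}_K(\nabla w,\nabla w)\big]. \tag{5}$$
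Second, if $|\nabla u|\le L$ and $|\Delta u|\le M$ on $B_{2s}$, then
$$\operatorname{avg}_{B_s}|\nabla^2u|^2\le C\big(s^{-2}\operatorname{osc}_{B_{2s}}|\nabla u|^2+s^{-1}LM+L^2+M^2\big). \tag{6}$$
To obtain (6), test (3) with a cutoff and integrate the term $\langle\nabla u,\nabla\Delta u\rangle$ by parts. The resulting inequality extends to $D(\Delta)$ by heat regularization.

**Blow-ups** [AH, Ki, G3, ABS]. Let $x_k\to x$ and $r_k\to0$. After normalizing the measures, a subsequence of $(X,d/r_k,x_k)$ converges to an RCD$(0,N)$ space of essential dimension at most $n$. We call it a *blow-up at $x$*.

If functions with locally uniformly bounded gradients and Laplacians converge locally uniformly along this sequence, their Laplacians and gradient pairings converge weakly. On an RCD$(0,N)$ space, $k$ harmonic functions with orthonormal gradients are the Euclidean coordinates of a splitting $\mathbb R^k\times Z$. A line also gives a splitting.

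## 3. Two regularity lemmas

**Lemma 1.** *Let $u^1,\dots,u^n$ be Lipschitz near $x_0$, with bounded Laplacians. Suppose $a^{ij}=\langle\nabla u^i,\nabla u^j\rangle$ is Hölder continuous and invertible at $x_0$. Then, near $x_0$:*

- *$u$ is a bi-Lipschitz map onto an open subset of $\mathbb R^n$;*
- *$d$ is locally the distance of $g=a^{-1}$;*
- *$m=\rho\,dx$ with $\rho>0$, and $a,\rho$ are Hölder continuous and in $W^{1,2}$.*

*There is also a chart with these properties whose coordinates are harmonic.*

*Proof.* In any blow-up at a point $x$ near $x_0$, the maps $(u-u(x_k))/r_k$ subconverge to a harmonic map with constant Gram matrix $a(x)$. By splitting and the dimension bound, this map is an isometry onto $(\mathbb R^n,g(x))$. Hence
$$|u(y)-u(z)|_{g(x)}/d(y,z)\to1\qquad\text{as }y,z\to x,\ y\ne z.$$
So $u$ is locally bi-Lipschitz and carries lengths to $g$-lengths.

For $\xi$ close to $u(x)$, the minimum of $|u-\xi|$ on a small closed ball about $x$ is attained at an interior point $y$. If $u(y)\neq\xi$, the blow-up of $u$ centred at $y$ takes values in a half-space, which is impossible. Thus $u$ is open. Since $X$ is geodesic, $d$ is locally the distance of $g$.

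Let $a\in C^{2\beta}$ with $0<\beta\le1/2$. By (6), $\operatorname{avg}_{B_s}|\nabla a|^2\le Cs^{2\beta-2}$. The same bound holds for $b_k=\operatorname{div}(g_{kj}\nabla u^j)$ in place of $\nabla a$. For smooth compactly supported $\phi$, the chain rule gives
$$\int\partial_k\phi\,dm=\int\langle\nabla(\phi\circ u),g_{kj}\nabla u^j\rangle\,dm=-\int\phi\,b_k\,dm.$$
A distribution whose derivatives are measures is a $BV$ function. Therefore $m=\rho\,dx$ and $\partial\rho=b\rho$. On a Euclidean ball $E_s$ of radius $s$, with $\rho_{E_s}$ the Lebesgue average,
$$\int_{E_s}|\rho-\rho_{E_s}|\,dx\le Cs\int_{E_s}|b|\,dm\le Cs^\beta\int_{E_s}\rho\,dx.$$
Thus $|\rho_{E'}/\rho_{E_s}-1|\le Cs^\beta$ for every ball $E'\subset E_s$ of radius at least $s/2$. Summing over dyadic scales shows that $\log\rho\in C^\beta$. Also $\partial\rho=b\rho\in L^2$.

The Sobolev space and Dirichlet form are now locally the classical ones. Solve $\partial_i(\rho a^{ij}\partial_jh^k)=0$ on a ball $E_s$ about $x_0$, with boundary values $x^k$. Schauder estimates [GT, §8.11] give $h\in C^{1,\beta}$ and $|Dh-I|\le Cs^\beta$. For small $s$, the preceding argument applies to $h$. ∎

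Call the resulting chart a *Hölder harmonic chart*. In it,
$$\partial_i(\rho a^{ij})=0,\qquad \Delta=a^{ij}\partial_i\partial_j. \tag{7}$$
A Lipschitz function with bounded Laplacian then lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$. Indeed, after cutting off, solve the nondivergence Dirichlet problem [GT, Theorem 9.15] and use uniqueness for the divergence-form problem. The same argument applies on a product of two charts.

The Hessians $\nabla^2x^k$ are given by the Christoffel symbols, so $|\nabla^2x^k|\le C|\partial a|$. By (3),
$$\Delta a^{ij}=2\langle\nabla^2x^i,\nabla^2x^j\rangle+2\,\mathbf{Ric}(\nabla x^i,\nabla x^j). \tag{8}$$

**Lemma 2.** *Suppose that, in a Hölder harmonic chart, $\Delta a$ is a function with $|\Delta a|\le C(1+|\partial a|^2)$. Then the chart is a $W^{2,p}$ manifold.*

*Proof.* This is the classical argument for systems of quadratic growth [Gia]. Let $a,\rho\in C^\beta$. On a ball $E_R$, let $h$ have the boundary values of $a$ and solve the homogeneous equation with coefficients frozen at the centre. The maximum principle gives $|a-h|\le CR^\beta$. Testing with $a-h$ yields
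$$\int_{E_R}|\partial(a-h)|^2\le CR^\beta\psi(R),\qquad \psi(R):=\int_{E_R}(1+|\partial a|^2).$$
By interior estimates for $h$, we have $\psi(s)\le C[(s/R)^n+R^\beta]\psi(R)$ for $s\le R$. Iteration gives $\psi(s)\le Cs^{n-\beta/2}$. The same comparison now gives
$$\int_{E_s}|\partial a-(\partial a)_{E_s}|^2\le C(s/R)^{n+2}\int_{E_R}|\partial a-(\partial a)_{E_R}|^2+CR^{n+\beta/2}.$$
By iteration and Campanato's criterion, $\partial a$ is Hölder continuous. Hence $\Delta a$ is locally bounded and $a\in W^{2,p}_{\rm loc}$. By (7), $\partial_k\log\rho=-g_{kj}\partial_ia^{ij}$, so $\rho$ and $V$ are also in $W^{2,p}_{\rm loc}$. ∎

On a $W^{2,p}$ manifold, $\mathbf{Ric}=\mathrm{Ric}_V\,m$. For coordinate functions this follows from (8) and the classical Bochner formula, and (4) extends it to all test functions. In particular, $\mathrm{Ric}_V\ge Kg$.

## 4. The Gigli–Mantegazza metric

Fix a vector space $\mathcal D$ of test functions that has a countable basis and is dense in $W^{1,2}$. For fixed $t$, choose representatives of $\nabla P_tf$ linearly in $f\in\mathcal D$. Following [Ga], for $v\in\mathbb R^n$ put
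$$\mathcal B(f,h)=P_t\langle\nabla f,\nabla h\rangle(x),\qquad \mathcal L_v(f)=\langle\nabla P_tf(x),v\rangle,$$
$$\mathcal J(f)=2\mathcal L_v(f)-\mathcal B(f,f),\qquad \tilde g_t(v,v)=\sup_{f\in\mathcal D}\mathcal J(f).$$
Thus $\tilde g_t(v,v)$ is the squared $\mathcal B$-dual norm of $\mathcal L_v$. By (2), for almost every $x$ it is a quadratic form bounded by $e^{-2Kt}|v|^2$.

For a Lipschitz curve $\gamma$ and almost every $s$,
$$|\dot\mu_{t,\gamma_s}|_{W_2}^2=\sup_{f\in\mathcal D}\Big\{2\frac d{ds}P_tf(\gamma_s)-P_t|\nabla f|^2(\gamma_s)\Big\}. \tag{9}$$
This is the dual formula for Wasserstein speed [GH]. It suffices to use $\mathcal D$ because $\mu_{t,\gamma_s}\le C_{t,\gamma}\,m$.

In a $W^{2,p}$ chart, $\nabla P_tf$ is continuous. There $\tilde g_t$ is defined at every point, and by density the supremum may be taken over all test functions.

**Proposition 3.** *Let $x$ range over a compact subset of a $W^{2,p}$ chart in which $\mathrm{Ric}_V$ is bounded, and let $|v|=1$. Let $u$ be a quadratic polynomial with $\nabla u(x)=v$, $\nabla^2u(x)=0$ and $u(x)=0$, multiplied by a fixed smooth cutoff. Then, uniformly in $x$ and $v$,*
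$$\tilde g_t(v,v)=1-2\int_0^tP_s\big[\mathrm{Ric}_V(\nabla u,\nabla u)\big](x)\,ds+O(t^{5/4}).$$

*Proof.* By (7), $\Delta u$ is Lipschitz. Since $g\in C^{1,1/2}$, we have $|\nabla^2u|^2\le Cd_x$, and hence
$$\int_0^tP_s|\nabla^2u|^2(x)\,ds\le Ct^{3/2}. \tag{10}$$
For a test function $h$, put $h_s=P_{t-s}h$. Let $Y=2\,\mathrm{Ric}_V^\sharp\nabla u+\nabla\Delta u$, which is bounded. Differentiating $P_s\langle\nabla u,\nabla h_s\rangle(x)$ in $s$ and using (3) expresses the residual as
$$\mathcal R(h):=\mathcal B(u,h)-\mathcal L_v(h)=\int_0^tP_s\big[2\langle\nabla^2u,\nabla^2h_s\rangle+\langle Y,\nabla h_s\rangle\big](x)\,ds. \tag{11}$$
By (5),
$$\int_0^tP_s|\nabla^2h_s|^2(x)\,ds\le C\big[\mathcal B(h,h)-e^{2Kt}|\nabla P_th|^2(x)\big]. \tag{12}$$
Equations (10)–(12) and (2) give $|\mathcal R(h)|\le Ct^{3/4}\mathcal B(h,h)^{1/2}$. The exact identity $\mathcal J(u+h)=\mathcal J(u)-2\mathcal R(h)-\mathcal B(h,h)$ squares this error:
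$$0\le\tilde g_t(v,v)-\mathcal J(u)\le Ct^{3/2}.$$

It remains to compute $\mathcal J(u)=\mathcal B(u,u)-2\mathcal R(u)$. By (3) and (10),
$$\mathcal B(u,u)=1+2\int_0^tP_s\big[\mathrm{Ric}_V(\nabla u,\nabla u)+\langle\nabla\Delta u,\nabla u\rangle\big](x)\,ds+O(t^{3/2}).$$
Since $\Delta u$ is Lipschitz, $\|\nabla P_su-\nabla u\|_\infty\le Cs$. So for $h=u$ the right side of (12) is $O(t)$, and (11) becomes
$$\mathcal R(u)=\int_0^tP_s\langle Y,\nabla u\rangle(x)\,ds+O(t^{5/4}).$$
The terms containing $\nabla\Delta u$ cancel in $\mathcal J(u)$, which leaves the stated formula. ∎

## 5. Proof of Theorem A

Assume (iii). Since $P_s|\nabla u|^2(x)=1+O(s)$, Proposition 3 gives $\tilde g_t\ge(1-2\kappa t-Ct^{5/4})g$ locally. With (9), this proves (ii). Clearly (ii) implies (i).

Now assume (i). Fix $\kappa'$, $t_0$ and an open $U$ as in (i), with $\operatorname{diam}U<1$.

### Step 1. A lower bound for the metric

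We claim that for each $t<t_0$ and almost every $x\in U$,
$$e^{-2\kappa't}|v|^2\le\tilde g_t(v,v)\le e^{-2Kt}|v|^2\qquad\text{for all }v. \tag{13}$$
Only the lower bound needs proof. Let $\Sigma$ be countable and dense in $U$. For $y\in\Sigma$, put
$$A=\{x\in U:\tilde g_t(\nabla d_y,\nabla d_y)<e^{-2\kappa't}\}.$$
Apply (i) to short subarcs of $\gamma_{zy}$. By (1) and (9), $\gamma_{zy}(s)\notin A$ for almost every $(z,s)$. On the other hand, $1_A(\gamma_{\cdot\,y}(s))\to1_A$ in $L^1(U)$ as $s\to0$, by the first bound in (1) and approximation by continuous functions. Hence $m(A)=0$.

It remains to show that the vectors $\pm\nabla d_y(x)$, $y\in\Sigma$, are dense in the unit sphere for almost every $x\in U$. Fix $h\in\mathcal D$ and $\lambda\ge0$. Let $x\in U$ be a density point of
$$A'=\{|\langle\nabla h,\nabla d_y\rangle|\le\lambda\text{ for all }y\in\Sigma\}.$$
For $y\in\Sigma\cap B_r(x)$, integrate (1) over $s\in[0,1-\varepsilon]$ and average over $z\in B_{\varepsilon r}(x)$. This gives
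$$|h(y)-h(x)|\le(\lambda+C_h\varepsilon)r+C_{h,\varepsilon}\,r\,\frac{m(B_{3r}(x)\setminus A')}{m(B_r(x))}.$$
So the slope of $h$ at $x$ is at most $\lambda$. Therefore $|\nabla h|=\sup_{y\in\Sigma}|\langle\nabla h,\nabla d_y\rangle|$ almost everywhere in $U$. The gradients of countably many $h\in\mathcal D$ are dense in $\mathbb R^n$ at almost every point. This proves the density claim, and hence (13).

### Step 2. The maximizers are almost orthonormal

Put $t=r^2<t_0$. Call $x\in U$ *good for $r$* if (13) holds at $x$ and
$$|\nabla P_tf|(x)\le e^{-K(t-\tau)}P_{t-\tau}|\nabla P_\tau f|(x)\qquad(f\in\mathcal D,\ 0<\tau<t).$$
By (2), almost every point is good. Indeed, by continuity it suffices to check rational $\tau$ and rational combinations of the basis.

Fix a good $x$. In the $\mathcal B$-completion of $\mathcal D$, let $\varphi^i$ represent $\mathcal L_{e_i}$. It is the maximizer of $\mathcal J$ for $v=e_i$, and
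$$\mathcal B(\varphi^i,\varphi^j)=\tilde g_t(e_i,e_j)=\delta^{ij}+O(t).$$
Choose $f^i\in\mathcal D$ within distance $t$ of $\varphi^i$. For a unit vector $v$, the function $f_v=\sum v_if^i$ satisfies
$$|\nabla P_tf_v|(x)\ge1-Ct,\qquad P_t|\nabla f_v|^2(x)\le1+Ct.$$
For $\tau\in[t/4,t/2]$, put $w_v=P_\tau f_v$ and $w^i=P_\tau f^i$. Then
$$P_{t-\tau}|\nabla w_v|(x)\ge1-Ct,\qquad P_{t-\tau}|\nabla w_v|^2(x)=1+O(t). \tag{14}$$
By (2), the function-valued bilinear form
$$D(f,h)=e^{-2K\tau}P_\tau\langle\nabla f,\nabla h\rangle-\langle\nabla P_\tau f,\nabla P_\tau h\rangle$$
is nonnegative. By (14),
$$P_{t-\tau}\big[(|\nabla w_v|-1)^2+D(f_v,f_v)\big](x)\le Ct.$$
The Harnack inequality and (2) give
$$P_\tau|\nabla f_v|^2+|\nabla w_v|+r|\Delta w_v|\le C\qquad\text{on }B_{16r}(x). \tag{15}$$
Set $G^{ij}=\langle\nabla w^i,\nabla w^j\rangle$. The Gaussian lower bound and polarization yield
$$\operatorname{avg}_{B_{4r}(x)}\Big(|G-I|^2+\sum_iD(f^i,f^i)\Big)\le Cr^2. \tag{16}$$
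Finally, integrate (5) over $[t/4,t/2]$. By (14), the result is $O(t)$. So we can fix $\tau$ such that also
$$\sum_i\mathbf{Ric}_K(\nabla w^i,\nabla w^i)(B_{2r}(x))\le Cm(B_r(x)). \tag{17}$$

### Step 3. Gradients are Hölder continuous

Let $R$ be small, and let $u$ be a test function with $\|\nabla u\|_\infty+R\|\Delta u\|_\infty\le1$. With $\alpha=2/(N+4)$, we claim that $|\nabla u|$ has a representative satisfying
$$\big||\nabla u|(y)-|\nabla u|(z)\big|\le C\,(d(y,z)/R)^\alpha\qquad(y,z\in U). \tag{18}$$

Let $y\in U$ and $s\le r\le R$. Choose $x\in B_r(y)$ good for $r$, and put
$$q^i=e^{-2K\tau}P_\tau\langle\nabla u,\nabla f^i\rangle.$$
By (2) and (15), $q$ is $C/r$-Lipschitz on $B_{4r}(x)$. By (2) again, $D(u,u)\le C$ and
$$\|\nabla P_\tau u-\nabla u\|_\infty\le\int_0^\tau\|\nabla P_\sigma\Delta u\|_\infty\,d\sigma\le Cr/R.$$
Cauchy–Schwarz for $D$ therefore gives
$$|q^i-\langle\nabla u,\nabla w^i\rangle|\le CD(f^i,f^i)^{1/2}+Cr/R\qquad\text{on }B_{4r}(x).$$
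The matrix $W$ with rows $\nabla w^i$ is square, and $WW^T=G$. Hence $\big||W\xi|-|\xi|\big|\le|G-I||\xi|$ for all $\xi$. With (16), this shows
$$\operatorname{avg}_{B_{4r}(x)}\big||\nabla u|-|q|\big|^2\le C(r/R)^2.$$
Consequently,
$$\operatorname{avg}_{B_s(y)}\big||\nabla u|-|q(y)|\big|^2\le C(s/r)^2+C(r/s)^N(r/R)^2.$$
The choice $r=R(s/R)^{1-\alpha}$ bounds the right side by $C(s/R)^{2\alpha}$. Campanato's criterion proves (18).

### Step 4. Charts and the Ricci bound

Let $U'\Subset U$, let $r$ be small, and let $x$ be a good point within distance $r$ of $U'$. Take a cutoff $\chi$ equal to $1$ on $B_{4r}(x)$ and supported in $B_{8r}(x)$. By (15), we may apply (18) with $R=r$ to a fixed multiple of $\chi\,(w_v-w_v(x))$.

Thus $G$ has $C^\alpha$ seminorm at most $Cr^{-\alpha}$ on $B_{4r}(x)$. Together with (16), this gives $|G-I|\le1/2$ on $B_{2r}(x)$ for small $r$. Good points are dense, so Lemma 1 provides a Hölder harmonic chart at every point of $U'$.

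For a test function $u$, we have $\nabla u=\sum c_i\nabla w^i$ on $B_{2r}(x)$, where $c=G^{-1}(\langle\nabla u,\nabla w^j\rangle)_j$. These coefficients are continuous by (18), lie in $W^{1,2}_{\rm loc}$, and are bounded by $C\|\nabla u\|_\infty$. From (4), (17) and $\mathbf{Ric}_K\ge0$ we get
$$\mathbf{Ric}_K(\nabla u,\nabla u)(B_{2r}(x))\le C\|\nabla u\|_\infty^2\,m(B_r(x)).$$
This holds for all small $r$ and a dense set of centres. By doubling and a covering argument,
$$0\le\mathbf{Ric}_K(\nabla u,\nabla u)\le C\|\nabla u\|^2_\infty\,m\qquad\text{on }U'.$$
Equation (8) and Lemma 2 show that $U'$ is a $W^{2,p}$ manifold with locally bounded $\mathrm{Ric}_V$.

Proposition 3 now applies. At Lebesgue points of $\mathrm{Ric}_V$, the Gaussian upper bound gives $(\tilde g_t(v,v)-1)/t\to-2\,\mathrm{Ric}_V(v,v)$. Using (13) along a sequence $t\to0$, we get $\mathrm{Ric}_V\le\kappa'g$ almost everywhere. Since $\kappa'>\kappa$ was arbitrary, (iii) follows. ∎

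## 6. Proof of Theorem B

Fix $\kappa'>\kappa$. Each point of $\Omega$ has a bounded neighbourhood $U$ with $\vartheta^+\le\kappa'$ on $U\times U$ off the diagonal. With $\Phi=d^2$, we have
$$\liminf_{t\downarrow0}\frac{W_2^2(\mu_{t,x},\mu_{t,y})-\Phi(x,y)}t\ge-2\kappa'\Phi(x,y)\qquad(x,y\in U). \tag{19}$$
No uniformity in $(x,y)$ is assumed. We shrink $U$ as needed.

### Step 1. The functions $d_y^2$ have bounded Laplacian

Let $Q_t=P_t\otimes P_t$. As in [ES], use the product coupling. By (19), $\liminf(Q_t\Phi-\Phi)/t\ge-C$ on $U\times U$.

Let $\chi$ be a cutoff supported in $U$, and put $\theta=\chi\otimes\chi$ and $F=\theta\Phi$. At a point $z\in X^2$,
$$Q_tF-F=\theta(Q_t\Phi-\Phi)+\Phi(Q_t\theta-\theta)+Q_t\big[(\theta-\theta(z))(\Phi-\Phi(z))\big].$$
The last two terms are $O(t)$, uniformly on $U\times U$. Elsewhere $F=0\le Q_tF$. Hence $\liminf(Q_tF-F)/t\ge-C_0$ everywhere.

Let $C_1>C_0$. Suppose $H(t,z)=F(z)-Q_tF(z)-C_1t$ is positive somewhere on $[0,1]\times X^2$. Since $F\geq0$ has compact support, $H$ attains its maximum at some $(t,z)$, and $t>0$. For $0<s<t$, the inequality $H(t,z)\ge Q_s[H(t-s,\cdot)](z)$ reads $Q_sF(z)-F(z)\le-C_1s$. This is a contradiction. Therefore $Q_tF-F\ge-C_1t$ for all $t\le1$.

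Integrate against $\phi\otimes\psi$, where $\phi,\psi\ge0$ are test functions supported in the interior of $\{\chi=1\}$. Letting $t\to0$ gives
$$\iint\Phi\,(\Delta\phi\otimes\psi+\phi\otimes\Delta\psi)\ge-C_1\int\phi\int\psi.$$
Laplacian comparison bounds each of the two terms from above by $C\int\phi\int\psi$. So each is also bounded from below. Letting $\psi m$ concentrate at a point and shrinking $U$, we obtain
$$|\Delta d_y^2|\le C\quad\text{on }U,\qquad\text{for every }y\in U. \tag{20}$$

### Step 2. Charts

The bound (20) is scale invariant. It therefore holds globally, for every centre, on any blow-up at a point of $U$. In particular, $|\Delta d_y|\le C/d_y$ there.

Write the blow-up as $\mathbb R^k\times Z$, where $Z$ contains no line. The factor $Z$ inherits these bounds.

- If $Z$ is noncompact, a limit of normalized distance functions from divergent points is harmonic with unit gradient. This splits $Z$, which is impossible.
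- If $Z$ is compact and not a point, blow up $d_z-\max d_z$ at a maximum point. The limit is a nonpositive harmonic function with unit gradient, contradicting the splitting theorem.

So every blow-up is $\mathbb R^k$ for some $k\le n$. Hence, for $y$ in a small ball and $r$ small, $(X,d/r,y)$ is close to exactly one of $\mathbb R^0,\dots,\mathbb R^n$. By continuity in $(y,r)$ and connectedness, it is always the same one. It is $\mathbb R^n$, because points with tangent cone $\mathbb R^n$ are dense.

Fix $x\in U$. Along a blow-up centred at $x$ with scales $r\to0$, choose points $y_i$ converging to $e_i\in\mathbb R^n$. On $B_{r/2}(x)$ we have $|\nabla d_{y_i}|=1$ and $|\Delta d_{y_i}|\le C/r$. As in [HZ], (6) gives
$$\operatorname{avg}_{B_s(z)}|\nabla^2d_{y_i}|^2\le C/(rs)\qquad(z\in B_{r/4}(x),\ s\le r/8).$$
By the Poincaré inequality, the Gram matrices $\langle\nabla d_{y_i},\nabla d_{y_j}\rangle$ are uniformly $C^{1/2}$ near $x$ after rescaling. They converge weakly to their Euclidean counterparts, so their values at $x$ tend to $I$. Lemma 1 now gives a Hölder harmonic chart at $x$. We work in this chart.

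### Step 3. A differential inequality for $\Phi$

By (20) and the remark after (7), $\Phi\in W^{2,p}_{\rm loc}(U\times U)$ for all $p<\infty$. So $\Phi$ has a second-order Taylor expansion, given by its weak derivatives, at almost every $(x,y)$.

Let $Z_t$ have law $\mu_{t,x}$, and let $\zeta(z)$ be $z-x$ times a smooth cutoff equal to $1$ near $x$. Since $\Delta\zeta$ is bounded and vanishes near $x$, we have $\mathbb E\zeta(Z_t)=o(t)$. Moreover,
$$\zeta(Z_t)/\sqrt{2t}\ \longrightarrow\ \mathcal N(0,a(x))\quad\text{in law}, \tag{21}$$
with bounded fourth moments. Indeed, $\psi(s)=\mathbb E\exp(i\xi\cdot\zeta(Z_{st})/\sqrt{2t})$ satisfies $\psi'=-\frac12a^{jk}(x)\xi_j\xi_k\psi+o(1)$ uniformly on $[0,1]$. The moment bound follows from the Gaussian estimate.

Let $\sigma=(\sigma_1,\dots,\sigma_n)$ be any $g$-orthonormal frame of class $C^0\cap W^{1,2}$, for example $a^{1/2}$. By (21) and the gluing lemma, $\mu_{t,x}$ and $\mu_{t,y}$ can be coupled so that the rescaled pair converges in law to $(\sigma(x)\Xi,\sigma(y)\Xi)$, with a single standard Gaussian vector $\Xi$. Taylor's formula and (19) give
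$$\sum_kD^2\Phi\big[(\sigma_k(x),\sigma_k(y))^{\otimes2}\big]\ge-2\kappa'\Phi\qquad\text{almost everywhere}, \tag{22}$$
where $D^2$ is the coordinate Hessian.

### Step 4. Passing to the diagonal

For $|v|<1$ put
$$F_\varepsilon(x,v)=\varepsilon^{-2}\Phi(x,x+\varepsilon v),\qquad \eta_k=\varepsilon^{-1}\big(\sigma_k(x+\varepsilon v)-\sigma_k(x)\big).$$
With summation over $i,j,k$, inequality (22) becomes
$$a^{ij}\partial_{x^i}\partial_{x^j}F_\varepsilon+2\sigma_k^i\eta_k^j\,\partial_{x^i}\partial_{v^j}F_\varepsilon+\eta_k^i\eta_k^j\,\partial_{v^i}\partial_{v^j}F_\varepsilon\ge-2\kappa'F_\varepsilon. \tag{23}$$
We have $F_\varepsilon\to g_x(v,v)$ locally uniformly, and $|\partial_{v^j}F_\varepsilon|\le C$.

We claim that $\partial_{x^i}F_\varepsilon$ is bounded in $L^2_{\rm loc}$. Let $y=x+\varepsilon v$. Translating $\gamma_{xy}$ by a small vector $h$ gives a competitor, so
$$F_\varepsilon(x+h,v)-F_\varepsilon(x,v)\le C\int_0^1|g(\gamma_{xy}(s)+h)-g(\gamma_{xy}(s))|\,ds.$$
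Square the positive part and integrate with respect to $dx\,dv=\varepsilon^{-n}dx\,dy$. Apply (1) in $x$ for $s\le1/2$ and in $y$ for $s\ge1/2$. The remaining variable ranges over a ball of radius $C\varepsilon$, so the result is at most $C\|g(\cdot+h)-g\|_{L^2}^2\le C|h|^2$. Exchanging the roles of $x$ and $x+h$ bounds the negative part. This proves the claim.

Write $D_v=v^j\partial_{x^j}$. In $L^2_{\rm loc}$ we have
$$\eta_k\to D_v\sigma_k,\qquad \partial_{v^j}\eta_k=(\partial_j\sigma_k)(x+\varepsilon v)\to\partial_j\sigma_k.$$
Test (23) against $\rho(x)\phi(x,v)$ with $0\le\phi\in C_c^\infty$. In the first term, move both derivatives onto $\phi$ using (7). In the other two, integrate by parts once in $v$. The second term then pairs a weakly and a strongly convergent factor in $L^2$. The third pairs a weak-* convergent factor in $L^\infty$ with a strongly convergent one in $L^1$.

All terms therefore converge, and the limit is quadratic in $v$. For every constant vector $v$ we obtain, weakly,
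$$(\Delta g)(v,v)+4\sum_k(D_{\sigma_k}g)(v,D_v\sigma_k)+2\sum_k|D_v\sigma_k|_g^2\ge-2\kappa'g(v,v). \tag{24}$$
Here $\Delta$ acts on the components of $g$.

Thus $\Delta g$ is a matrix of measures bounded below by $-C(1+|\partial a|^2)I$. The chain rule gives $\Delta a=-a(\Delta g)a+O(|\partial a|^2)$, so $\Delta a\le C(1+|\partial a|^2)I$. By (8), $\Delta a\ge2Ka$. Lemma 2 shows that the chart is a $W^{2,p}$ manifold.

### Step 5. The constant

Now take $\sigma\in C^1$. We evaluate the left side of (24); the resulting identity is familiar from stochastic flows [ELL]. Let $\Gamma$ denote the Christoffel symbols, and set
$$S_{kl}=\langle\Gamma(\sigma_k,\sigma_l),v\rangle,\qquad T_{kl}=\langle\Gamma(\sigma_k,v),\sigma_l\rangle,\qquad M_{kl}=\langle D_v\sigma_k,\sigma_l\rangle.$$
Then $S$ is symmetric and $(D_{\sigma_k}g)(v,\sigma_l)=(S+T)_{kl}$. The matrix $\omega=T+M$, with entries $\langle\nabla_v\sigma_k,\sigma_l\rangle$, is antisymmetric. Differentiating $g=a^{-1}$ twice and using (8) gives
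$$(\Delta g)(v,v)=-2\,\mathrm{Ric}_V(v,v)-2|S|^2+2|S+T|^2.$$
So the left side of (24) equals
$$-2\,\mathrm{Ric}_V(v,v)-2|S|^2+2|S+\omega|^2=-2\,\mathrm{Ric}_V(v,v)+2|\omega|^2.$$
At any given point we can choose a $C^1$ orthonormal frame with $\nabla\sigma_k=0$ there. Then $|\omega|^2\le\varepsilon|v|^2$ nearby, and $\mathrm{Ric}_V\le(\kappa'+\varepsilon)g$ almost everywhere nearby. Covering $\Omega$ by countably many such neighbourhoods and letting $\varepsilon\downarrow0$, $\kappa'\downarrow\kappa$ proves (iii). ∎

## 7. Proofs of the corollaries

**Proof of Corollary C.** Part (a) follows from Theorem B, since $\vartheta^*$ is upper semicontinuous.

In (b), Theorems A and B give $\mathrm{Ric}_V=Kg$. The dimensional Bochner inequality [EKS] then reads $|\nabla^2u|^2\ge(\Delta u)^2/N$. For the function $u$ of Proposition 3, both sides are continuous. Evaluating at $x$ gives $0=\Delta u(x)=-\langle\nabla V,v\rangle$. Hence $V$ is constant and $\mathrm{Ric}_g=Kg$. Schauder estimates applied repeatedly to (8) give smoothness. ∎

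**Rough Ricci flows.** We use the setting of [KS1, ELS]. The space $X$ is compact, each slice $(X,d_t,m_t)$ is RCD$(K,N)$, and $|\log(d_t/d_s)|\le L|t-s|$. Also $m_t=e^{-f_t}m$ with $f$ Lipschitz in $(t,x)$.

Let $P_{t,s}$ be the heat propagator, $\nu^t_{s,x}$ its kernel measure, and $\mathsf W_s$ the quadratic Wasserstein distance of $d_s$. A *rough Ricci flow* satisfies two conditions. First, $\mathsf W_s(\nu^t_{s,x},\nu^t_{s,y})\le d_t(x,y)$ for $s<t$. Second, for almost every $t$ and every $\varepsilon>0$, there is an open cover such that any $x,y$ in a common member satisfy
$$\mathsf W_s^2(\nu^t_{s,x},\nu^t_{s,y})\ge(1-\varepsilon(t-s))\,d_t^2(x,y)\qquad\text{for $s<t$ close to $t$.} \tag{25}$$
The rough $N'$-super-Ricci condition, applied to Dirac masses, is
$$\mathsf W_s^2(\nu^t_{s,x},\nu^t_{s,y})\le d_t^2(x,y)-\frac2{N'}\int_s^t\big[\mathrm{Ent}_{m_r}(\nu^t_{r,x})-\mathrm{Ent}_{m_r}(\nu^t_{r,y})\big]^2dr. \tag{26}$$
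By [KS1, KS2], the density of $\nu^t_{s,x}$ is at most $C(t-s)^{-N/2}$, and
$$\operatorname{Lip}(P_{t,s}u)\le C\min\{\operatorname{Lip}u,\ (t-s)^{-1/2}\|u\|_\infty\}.$$

**Proof of Corollary D.** Let $\tau=t-s$, and let $\mu_{\tau,x}=p_\tau(x,\cdot)m_t$ be the static heat kernel of the slice at time $t$. We first show
$$\|\nu^t_{s,x}-\mu_{\tau,x}\|_{TV}\le C\tau,\qquad W_1(\nu^t_{s,x},\mu_{\tau,x})\le C\tau^{3/2}. \tag{27}$$
For Lipschitz $u$, put $u_r=P_{r,s}u$, $k_r=p_{t-r}(x,\cdot)$ and $I(r)=\int u_rk_r\,dm_r$. Then
$$I(t-)=\int u\,d\nu^t_{s,x},\qquad I(s)=\int u\,d\mu_{\tau,x}+O\Big(\tau\int|u|\,d\mu_{\tau,x}\Big).$$
The measures and gradient pairings at times $r$ and $t$ agree up to relative error $C(t-r)$. Hence the two heat equations give
$$|I'(r)|\le C\int\Big[(t-r)|\nabla u_r||\nabla k_r|+|u_r|\big(k_r+(t-r)|\partial_rk_r|\big)\Big]dm_t.$$
If $|u|\le1$, this is at most $C(1+\sqrt{(t-r)/(r-s)})$, which proves the first bound. If $u$ is $1$-Lipschitz with $u(x)=0$, the first bound gives $|u_r|\le d_t(x,\cdot)+C\sqrt\tau$. Then $|I'|\le C\sqrt\tau$, which proves the second.

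Since $d_t^2$ is Lipschitz, (27) gives
$$\mathsf W_t^2(\mu_{\tau,x},\mu_{\tau,y})\ge e^{-2L\tau}\,\mathsf W_s^2(\nu^t_{s,x},\nu^t_{s,y})-C\tau^{3/2}.$$
By (25), almost every slice satisfies $\vartheta^*\le L$. By Theorem B, it is a $W^{2,p}$ manifold.

On such a slice, the Gaussian bounds upgrade (21) to locally uniform, dominated convergence of the rescaled densities. Therefore
$$\mathrm{Ent}_{m_t}(\mu_{\tau,x})=-\tfrac n2\log(4\pi e\tau)+V(x)+o(1).$$
For $b,c\in[0,C\tau^{-N/2}]$ one has $|b\log b-c\log c|\le C(|b-c|+\tau)\log(1/\tau)$. So by (27), $\mathrm{Ent}_{m_s}(\nu^t_{s,x})$ has the same expansion. Now (25) and (26) give
$$\tfrac2{N'}(V(x)-V(y))^2\le\varepsilon\,d_t^2(x,y)$$
for nearby $x,y$. As $\varepsilon$ is arbitrary, $\nabla V=0$. Thus $m_t$ is a multiple of Riemannian volume. ∎

## 8. An example

On $S^1\times\mathbb T^2$, with coordinates $(s,x)$, let
$$g=e^{2\phi(x)}ds^2+dx^2,\qquad m=ds\,dx.$$
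Here $\phi$ is even, smooth away from $0$, and equal to $(x_1^2-x_2^2)\log|x|$ near $0$. The coordinates are harmonic, $V=\phi\in W^{2,p}$, and
$$\mathrm{Ric}_V=-(\Delta_x\phi)\,e^{2\phi}ds^2-d\phi\otimes d\phi$$
is bounded. Mollifying $\phi$ keeps $\mathrm{Ric}_V$ and $\nabla V$ uniformly bounded. By stability, the space is RCD$(K,4)$ for some $K$. It satisfies (iii), and hence Sturm's weak bound by Theorem A. Its sectional curvature is unbounded, so the metric is not $C^{1,1}$.

Suppose $\vartheta^*(o)<\infty$ at $o=(0,0)$. By (20), $d_o^2$ is $C^1$ near $o$. By symmetry, its gradient at $(\delta,0)$ is parallel to $\partial_s$ for small $\delta>0$. So a geodesic from $o$ to $(\delta,0)$ arrives tangent to the circle $\{x=0\}$. The Christoffel symbols are log-Lipschitz, so Osgood's uniqueness theorem forces the geodesic to lie in that circle. Its length is then $\delta$.

However, the curve $x(s)=(\varepsilon\sin(\pi s/\delta),0)$ has the same endpoints and length
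$$\delta+\tfrac\delta2\,\varepsilon^2\log\varepsilon+O(\varepsilon^2)<\delta$$
for small $\varepsilon$. Hence $\vartheta^*(o)=\infty$. In particular, Sturm's weak and strong upper bounds are not equivalent on RCD$(K,N)$ spaces.
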